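\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\dev}{\mathrm{dev}}
\begin{document}

\title{\textbf{Infinite cycles of the interchange process on nonamenable graphs}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the interchange process has infinite cycles at all large times on
every nonamenable Cayley graph. On every bounded degree expander it has
macroscopic cycles at bounded times, and their lengths approach the
Poisson--Dirichlet law as the time grows.
\end{abstract}

\section{Introduction}

This paper is about the cycles of the interchange (or random stirring) process.
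Each vertex of a graph carries a labelled particle, and each edge carries a
Poisson clock of rate one. When a clock rings, the two particles on its edge
change places. By time $T$ the particles have undergone a random permutation
$\pi_T$.

The model is easy to define, but its cycles are understood on few graphs.
T\'oth \cite{T} showed that weighting $\pi_T$ by $2^{\#\text{cycles}}$
represents the quantum Heisenberg ferromagnet at inverse temperature $T$, and
he conjectured that $\pi_T$ has infinite cycles on $\mathbb{Z}^\nu$,
$\nu\geq3$, for large $T$. Angel \cite{A} found infinite cycles on regular
trees of degree at least five, for an interval of times. Hammond \cite{H}
obtained them for all large $T$ on trees in which every vertex has at least two
offspring. Elboim and Sly \cite{ES} proved the conjecture for $\nu\geq5$. The
natural class to consider after trees is that of nonamenable Cayley graphs. To
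our knowledge the question has remained open there.

On a finite graph one asks for cycles containing a positive fraction of the
vertices. Schramm \cite{S} proved that on the complete graph their lengths
follow the Poisson--Dirichlet law, and the same law is conjectured much more
generally \cite{GUW}. Poudevigne \cite{P} found macroscopic cycles at bounded
times on random regular graphs of large enough degree. For a general regular
graph, Alon and Kozma \cite{AK} obtained them after the mixing time of the
random walk. On an expander with $n$ vertices this time is of order $\log n$.

In what follows we settle the question for all nonamenable Cayley graphs and
for all bounded degree expanders. Our starting point is the construction of
Ising states on a tree by Gandolfo, Ruiz and Shlosman \cite{GRS}. They observe
that the energy of a contour is proportional to its \emph{volume}, with enough
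room to tolerate any sparse set of frustrated bonds, while the number of
connected subgraphs is only exponential in the volume. We treat a finite cycle
$C$ as such a contour. Its energy is of order $T|C|$, by nonamenability. But
$C$ is not connected: its consecutive points are at distance of order $T$, so
its entropy is of order $T|C|$ as well. The new step is to show that a finite
cycle is forced to return many times near each of its points, apart from a
sparse exceptional set. This reduces the entropy by as large a factor as we
wish.

\section{New infinite cycles}

Let $G=(V,E)$ be a connected graph with degrees at most $d$. We write
$\pi_t(x)$ for the position at time $t$ of the particle which started at $x$,
and $C_T(x)$ for the cycle of $\pi_T$ through $x$. A single particle performs
the random walk with semigroup $P_t=e^{t\Delta}$, where
$\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$.

For infinite $G$, let $\gamma$ be the bottom of the spectrum of $-\Delta$ in
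$\ell^2(V)$. Then $G$ is nonamenable exactly when $\gamma>0$. A transitive
graph is \emph{unimodular} if it obeys the mass transport principle:
$\sum_xF(o,x)=\sum_xF(x,o)$ for every $F\geq0$ which is invariant under the
diagonal action of the automorphisms. All Cayley graphs are unimodular. See
\cite[Chapters 6 and 8]{LP} for these facts.

\begin{theorem}\label{infinite}
Let $G$ be an infinite, transitive, unimodular and nonamenable graph, and let
$o\in V$. Then
\[
\lim_{T\to\infty}\PP\big(|C_T(o)|=\infty\big)=1 .
\]
In particular, there is $T_0=T_0(d,\gamma)$ such that for every $T\geq T_0$ the
permutation $\pi_T$ almost surely has infinite cycles.
\end{theorem}

\section{New macroscopic cycles}

Now let $G$ have $n<\infty$ vertices, and let $\gamma$ be the smallest nonzero
eigenvalue of $-\Delta$. Denote by $N$ the number of cycles of $\pi_T$, and by
$\lambda=(\lambda_1\geq\lambda_2\geq\dots)$ their lengths divided by $n$,
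followed by zeros. For $\theta>0$ put
\[
d\PP^\theta=\frac{\theta^N}{\EE\,\theta^N}\,d\PP .
\]
The case $\theta=1$ is the interchange process, and $\theta=2$ is the
Heisenberg ferromagnet.

The \emph{Ewens law} gives a permutation of $s$ points a weight proportional to
$\theta^{\#\text{cycles}}$. As $s\to\infty$, its ordered cycle lengths divided
by $s$ converge in distribution to the Poisson--Dirichlet law
$\mathrm{PD}(\theta)$, which lives on positive sequences with sum one
\cite{ABT}. The convergence holds coordinatewise, and hence in $\ell^2$, since
the $i$-th coordinate is at most $1/i$.

\begin{theorem}\label{PD}
Fix $d$ and $\theta>0$. Along any sequence of connected graphs with degrees at
most $d$, and of times $T$, such that $n\to\infty$ and $\gamma T\to\infty$, the
law of $\lambda$ under $\PP^\theta$ converges weakly in $\ell^2$ to
$\mathrm{PD}(\theta)$.
\end{theorem}

Here and below weak convergence of laws refers to the norm topology of
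$\ell^2$. For expanders the theorem has the following consequence.

\begin{theorem}\label{expander}
For all $d$ and all $\gamma_0,\theta,\epsilon>0$ there are $T_0$, $n_0$ and
$\alpha>0$ with the following property. Let $G$ have $n\geq n_0$ vertices,
degrees at most $d$ and $\gamma\geq\gamma_0$, and let $T\geq T_0$. Then, with
$\PP^\theta$-probability at least $1-\epsilon$, at least $(1-\epsilon)n$
vertices lie in cycles longer than $\alpha n$. (The time $T_0$ does not depend
on $n$.)
\end{theorem}

\section{Examples and comments}

\begin{enumerate}
\item Theorem \ref{infinite} applies to the regular tilings of the hyperbolic
plane, to the product of a regular tree of degree at least three with
$\mathbb{Z}^\nu$, and to every finite generating set of every nonamenable
group. The gap $\gamma$ may be arbitrarily small, and short loops in $G$ are
allowed.

\item If $1-e^{-T}<1/(d-1)$, the edges which have rung by time $T$ do not
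percolate, and all cycles are finite. So all these graphs have both phases. We
do not prove that a single critical time separates them.

\item On an expander, Theorem \ref{PD} applies as soon as $T\to\infty$, however
slowly. For $\theta=1$ this condition is necessary, since the expected fraction
of fixed points is at least $e^{-dT}$. Thus the long cycles reach equilibrium
well before the permutation does, which takes a time at least of order
$\log n$.

\item The proof of Theorem \ref{infinite} uses symmetry only for the mass
transport identity (\ref{mtp}) and for the final zero--one law. It does not
cover nonunimodular graphs. It also says nothing about $\mathbb{Z}^3$, where
the energy of a large cycle is not proportional to its volume.

\item We borrow several ideas besides that of \cite{GRS}. Studying cycles by
changing the permutation locally is the basis of the split--merge arguments of
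\cite{S} and \cite{P}. The interpretation of $q^N$ as a number of invariant
colourings underlies \cite{T}. Lemma \ref{liggett} is due to Liggett, and Lemma
\ref{trial} is the usual Doeblin splitting.
\end{enumerate}

\section{The proofs}

We start with three lemmas which are used for both infinite and finite graphs.
The first is a case of \cite[Proposition VIII.1.7]{L}.

\begin{lemma}\label{liggett}
For every finite $A\subset V$ and every bounded $f\geq0$,
\[
\EE\prod_{x\in A}f(\pi_t(x))\leq\prod_{x\in A}P_tf(x).
\]
\end{lemma}

\begin{proof}
Put $f_t=P_tf$ and $F_t(A)=\prod_{x\in A}f_t(x)$. If $\mathcal{L}$ is the
generator of the Markov chain $\pi_t(A)$, then
\[
(\partial_t-\mathcal{L})F_t(A)=\sum_{\{x,y\}\in E,\ x,y\in A}
\big(f_t(x)-f_t(y)\big)^2F_t(A\setminus\{x,y\})\geq0 .
\]
Hence $F_t\geq e^{t\mathcal{L}}F_0$.
\end{proof}

\begin{lemma}\label{trial}
For every $s$ there is $p=p(d,s)>0$ with the following property. Take a
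connected set $\Lambda$ of at most $s$ vertices and a time interval of length
one. There is an event of probability exactly $p$, determined by an independent
random variable and by the clocks of the edges meeting $\Lambda$ during this
interval, such that:
\begin{itemize}
\item on this event, no edge between $\Lambda$ and $V\setminus\Lambda$ rings
during the interval;
\item conditionally on it, the permutation of $\Lambda$ produced during the
interval is uniform.
\end{itemize}
\end{lemma}

\begin{proof}
For a permutation $\rho$ of $\Lambda$, let $E_\rho$ be the event that no
boundary edge rings and that the inner edges produce $\rho$. There are at most
$ds$ boundary edges, and finitely many possible connected graphs on $\Lambda$.
Therefore $\PP(E_\rho)\geq p/|\Lambda|!$ for some $p=p(d,s)>0$. When $E_\rho$
occurs, accept with probability $p/(|\Lambda|!\,\PP(E_\rho))$.
\end{proof}

We call this procedure a \emph{trial} on $\Lambda$, and the event a
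\emph{success}. Simultaneous trials on disjoint, non-adjacent sets use
different clocks, so they are independent.

\begin{lemma}\label{return}
Let $\pi'$ be a permutation of $V$, and let $Q\subset V$ be finite. There is a
permutation $\varphi$ of $Q$ such that the following holds for every
permutation $\rho$ of $Q$, extended by the identity outside $Q$. Each finite
cycle of $\pi'\rho$ which meets $Q$ intersects $Q$ in a cycle of $\varphi\rho$.
The cycles of $\pi'\rho$ which avoid $Q$ do not depend on $\rho$.
\end{lemma}

\begin{proof}
For $y\in Q$ let $\varphi(y)$ be the first point of $Q$ in the sequence
$\pi'(y),\pi'^2(y),\dots$, if there is one. This partial map is injective.
Extend it to a permutation of $Q$. If the $\pi'\rho$-orbit of $x\in Q$ returns
to $Q$, it first does so at $\varphi\rho(x)$. The cycles avoiding $Q$ are the
cycles of $\pi'$ avoiding $Q$.
\end{proof}

\noindent\textbf{Infinite graphs.} Let $G$ be as in Theorem \ref{infinite}, and
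write $B(x,R)$ for its balls. Fix $\delta\in(0,1)$ such that
\begin{equation}\label{delta}
\delta(2d+1)\log(2d^2)\leq\gamma/2 .
\end{equation}
Given $R$, call a vertex $x$ \emph{lonely} if
$|C_T(x)\cap B(x,R)|<1/\delta$. The next lemma says that the points of finite
cycles are seldom lonely. It is essential that $R$ does not depend on $T$.

\begin{lemma}\label{lonely}
For every $\kappa>0$ there are $R$ and $L$, depending only on $d,\delta,\kappa$,
such that for all $T\geq L$
\[
\PP\big(|C_T(o)|<\infty\text{ and }o\text{ is lonely}\big)\leq\kappa .
\]
\end{lemma}

\begin{proof}
Choose an integer $k\geq3/(\delta\kappa)$, put $p=p(d,k)$, and choose an
integer $L$ with $(1-p)^L\leq\kappa/3$. For $j=0,1,\dots,L-1$, select by a
fixed rule a connected set $\Lambda_j$ of $k$ vertices containing $\pi_j(o)$,
and make a trial on it during $[j,j+1]$. Stop at the first success, and call
its index $J$. The probability that there is no success is at most $\kappa/3$.

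Suppose that $J=j$. Put $Q=\pi_j^{-1}(\Lambda_j)$, so that $o\in Q$ and
$|Q|=k$. The permutation produced during $[j,j+1]$ equals $\psi\rho_0$, where
$\rho_0$ permutes $\Lambda_j$ and $\psi$ fixes each point of $\Lambda_j$. If
$\sigma$ is the permutation produced during $[j+1,T]$, then
\[
\pi_T=\pi'\rho,\qquad\pi'=\sigma\psi\pi_j,\qquad\rho=\pi_j^{-1}\rho_0\pi_j .
\]
Conditionally on $J=j$ and on $\pi_j,\psi,\sigma$, the permutation $\rho$ of
$Q$ is uniform. So is the permutation $\varphi\rho$ of Lemma \ref{return}, and
the length of its cycle through $o$ is uniform on $\{1,\dots,k\}$. Hence the
probability that a success occurs, that $C_T(o)$ is finite and that
$|C_T(o)\cap Q|<1/\delta$, is at most $1/(\delta k)\leq\kappa/3$.

It remains to make $Q\subset B(o,R)$ likely. For $j<L$ and any vertex $y$, both
$\dist(y,\pi_j(y))$ and $\dist(y,\pi_j^{-1}(y))$ have mean at most $dL$. So,
outside an event of probability at most
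\[
\frac{dL^2}{r}+d^{\,r+k+1}\,\frac{dL^2}{r'},
\]
we have for all $j<L$ that $\pi_j(o)\in B(o,r)$, and that
$\dist(y,\pi_j^{-1}(y))\leq r'$ for all $y\in B(o,r+k)$. Choose $r$ and then
$r'$ to make this probability at most $\kappa/3$, and take $R=r+k+r'$.
\end{proof}

Put $\ell(x)=\dist(x,\pi_T(x))$. A finite cycle $C$ of $\pi_T$ is called a
\emph{contour} if
\begin{equation}\label{contour}
\#\{x\in C:\ x\text{ is lonely}\}\leq\delta|C|,\qquad
\sum_{x\in C}\big(\ell(x)-dT\big)_+\leq\delta T|C| .
\end{equation}
The lonely points of a contour play the part of the sparse frustrated bonds in
\cite{GRS}. As in that paper, we now need one bound on the energy and one on
the entropy.

\begin{lemma}\label{energy}
For every finite nonempty $C\subset V$,
\[
\PP\big(\pi_T(C)=C\big)\leq e^{-\gamma T|C|}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{liggett} with $f=\mathbf{1}_C$, and by the inequality of
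arithmetic and geometric means, the probability is at most
\[
\prod_{x\in C}P_T\mathbf{1}_C(x)\leq
\left(\frac{\langle\mathbf{1}_C,P_T\mathbf{1}_C\rangle}{|C|}\right)^{|C|}.
\]
The norm of $P_T$ in $\ell^2(V)$ is $e^{-\gamma T}$.
\end{proof}

\begin{lemma}\label{entropy}
There is $c=c(d,\delta,R)$ such that, for all $T$ and $n$, every contour of
length $n$ through $o$ belongs to a deterministic family of at most
\[
4\exp\{(\gamma T/2+c)n\}
\]
sets of cardinality $n$.
\end{lemma}

\begin{proof}
Let $C$ be such a contour. Among its points which are not lonely, choose a
maximal set $Y$ with mutual distances greater than $2R$. The balls $B(y,R)$,
$y\in Y$, are disjoint, and each contains at least $1/\delta$ points of $C$.
Thus $|Y|\leq\delta n$. Let $Z$ consist of $Y$ and of the lonely points of $C$.
Then $|Z|\leq2\delta n$, and to every $x\in C$ we can assign $z(x)\in Z$ within
distance $2R$ of $x$, with $z(x)=x$ for $x\in Z$.

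For each $x\in C$ join $z(x)$ to $z(\pi_T(x))$ by an abstract edge. Since $C$
is a single cycle, the resulting multigraph on $Z$ is connected. Choose a
spanning tree. Its $|Z|-1$ edges come from distinct points $x$, and each can be
replaced by a path in $G$ of length at most $4R+dT+(\ell(x)-dT)_+$. Add a path
of length at most $2R$ from $o$ to $z(o)$. By (\ref{contour}), we get a
connected subgraph $\Gamma$ of $G$ which contains $o$ and $Z$, and has at most
\[
m=\delta n\big(8R+(2d+1)T\big)
\]
edges.

A connected subgraph containing $o$ and having $i$ edges is traced by a walk of
$2i$ steps from $o$. So there are at most $2d^{2m}$ possibilities for $\Gamma$.
Given $\Gamma$, there are at most $2^{m+1}$ possibilities for $Z$. Given $Z$,
the set $C$ lies in the union of at most $2\delta n$ balls of radius $2R$, each
having at most $M=d^{2R+1}$ vertices. Altogether there are at most
$4(2d^2)^m2^{2\delta Mn}$ possibilities. Now use (\ref{delta}).
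\end{proof}

\begin{proof}[Proof of Theorem \ref{infinite}]
Let $\kappa>0$, take $R$ and $L$ from Lemma \ref{lonely}, and let $T\geq L$.
Write $C=C_T(o)$. Let $h(x)\geq0$ be a function of $x$ and $\pi_T$ which is
covariant under the automorphisms of $G$. Let every vertex $x$ of a finite
cycle distribute the mass $h(x)$ equally among the points of that cycle. The
mass transport principle gives
\begin{equation}\label{mtp}
\EE\Big[\frac1{|C|}\sum_{x\in C}h(x);\ |C|<\infty\Big]
=\EE\big[h(o);\ |C|<\infty\big].
\end{equation}
We apply this to the indicator of loneliness, and to $(\ell(x)-dT)_+$. Since
$\ell(o)$ is dominated by a Poisson variable of mean $dT$, we have
$\EE(\ell(o)-dT)_+\leq\sqrt{dT}$. By Markov's inequality,
\[
\PP(C\text{ is finite and is not a contour})
\leq\frac{\kappa}{\delta}+\frac{\sqrt{dT}}{\delta T}.
\]
On the other hand, Lemmas \ref{energy} and \ref{entropy} give
\[
\PP(C\text{ is a contour})\leq4\sum_{n\geq1}e^{-(\gamma T/2-c)n},
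\]
where $c$ does not depend on $T$. Hence
$\limsup_{T\to\infty}\PP(|C|<\infty)\leq\kappa/\delta$. Here $\kappa$ is
arbitrary, $\delta$ was fixed beforehand, and all the bounds depend on $G$ only
through $d$ and $\gamma$.

Finally, the existence of an infinite cycle is an automorphism-invariant event
for the independent clocks of an infinite transitive graph. Its probability is
therefore zero or one.
\end{proof}

\noindent\textbf{Finite graphs.} Here we compare energy and entropy for all
$\pi_T$-invariant sets at once. To lower the entropy, we extract from the
process independent uniform shuffles of large groups of particles. For a
partition $\mathcal{P}$ of $V$ put
\[
S=S(\mathcal{P})=\sum_{g\in\mathcal{P}}\log(|g|+1).
\]

\begin{lemma}\label{groups}
For all $d$ and $\eta,K>0$ there are integers $L$ and $m$ with the following
property. On every connected graph with $n\geq m$ vertices and degrees at most
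$d$, the permutation $\pi_L$ has the law of a product $\tau\rho$, where:
\begin{itemize}
\item $\tau$ is a random permutation, defined jointly with a random partition
$\mathcal{P}$ such that $\PP(S>\eta n)\leq e^{-Kn}$;
\item given $(\tau,\mathcal{P})$, we have $\rho=\prod_{g\in\mathcal{P}}\rho_g$,
where the $\rho_g$ are independent uniform permutations of the parts $g$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $k$ with $k^{-1}\log(k+1)\leq\eta/2$, and then $m$ with
$(2k/m)\log2\leq\eta/2$. Divide $V$ into connected \emph{blocks} with sizes
between $m$ and $(d+1)m$. To do so, root a spanning tree and repeatedly cut off
a minimal subtree of descendants having at least $m$ vertices. Each such piece
has at most $dm$ vertices. Attach the remainder, if any, to the last piece. Put
$p=p(d,(d+1)m)$.

Label the particles by their initial positions, and call them all \emph{fresh}
at time zero. At each time $j=0,\dots,L-1$, select by a fixed rule a largest
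family of pairwise non-adjacent blocks, each containing at least $k$ fresh
particles. Make trials on these blocks during $[j,j+1]$. When a trial succeeds,
the fresh particles of its block form a new part $g$ of $\mathcal{P}$ and cease
to be fresh. The particles which are still fresh at time $L$ form parts of size
one. Put $\tau=\pi_L$.

The blocks with fewer than $k$ fresh particles hold at most $kn/m$ of them.
Suppose that more than $2kn/m$ particles are fresh. Then at least
$kn/((d+1)m^2)$ blocks hold $k$ or more. A block is adjacent to at most
$d(d+1)m$ others, so at least $bn$ trials are made in this step, where
$b=b(d,k,m)>0$. Each trial succeeds with probability $p$, independently of the
previous ones, and there can be at most $n$ successes in all. So the
probability that more than $2kn/m$ particles are fresh at time $L$ is at most
\[
\PP\big(\mathrm{Bin}(\lceil bnL\rceil,p)\leq n\big)\leq e^{n-pbnL/2}.
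\]
This is at most $e^{-Kn}$ for large $L$. Outside this event,
\[
S\leq\frac{2kn}{m}\log2+\frac{n}{k}\log(k+1)\leq\eta n .
\]

Now modify the motion as follows. At the beginning of the successful trial
which creates $g$, rearrange the particles of $g$ among their positions
according to an independent uniform permutation $\rho_g$. Then apply the
original permutation of the block. The composition is again a uniform
permutation of the block. So, conditionally on the past, each unit step of the
modified motion has the law of $\pi_1$, and the total permutation has the law
of $\pi_L$. A particle $x\in g$ follows its own original trajectory until $g$
is created, and the original trajectory of $\rho_g(x)$ afterwards, because
every rearrangement involves only the particles of its own part. The total
permutation is therefore $\tau\rho$.
\end{proof}

For $T\geq L$ we may thus replace $\pi_T$ by $\pi=\sigma\tau\rho$, where
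$\sigma$ is independent of $(\tau,\mathcal{P},\rho)$ and has the law of
$\pi_{T-L}$. We define $\PP^\theta$ on this larger space by the same density as
before. For $A\subset V$ put
\[
\dev(A)=\sum_{g\in\mathcal{P}}\Big(|A\cap g|-\frac{|A||g|}{n}\Big)_+
=\frac12\sum_{g\in\mathcal{P}}\Big||A\cap g|-\frac{|A||g|}{n}\Big| .
\]
From now on $\delta\in(0,1)$ is a free parameter, no longer subject to
(\ref{delta}).

\begin{lemma}\label{flat}
For every integer $q\geq2$,
\[
\EE[q^N\mid\tau,\mathcal{P}]\leq e^{qS}.
\]
If $e^{-\gamma(T-L)}\leq\delta/2$, then
\[
\PP\big(\exists A:\ \pi(A)=A,\ \dev(A)\geq\delta n\mid\tau,\mathcal{P}\big)
\leq e^{S-\delta^2n/2}.
\]
\end{lemma}

\begin{proof}
Fix $\tau$ and $\mathcal{P}$. Say that two colourings of $V$ with $q$ colours
have the same \emph{type} if each colour occurs equally often in them within
each part $g$. There are at most $e^{qS}$ types. The permutation $\rho$ sends a
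colouring in a type $\mathcal{A}$ to a uniform element of $\mathcal{A}$. So the
expected number of $\pi$-invariant colourings in $\mathcal{A}$ is
\begin{equation}\label{type}
\sum_{A\in\mathcal{A}}\PP(\sigma\tau\rho A=A)
=\frac1{|\mathcal{A}|}\sum_{A'\in\mathcal{A}}\PP(\sigma\tau A'\in\mathcal{A})
\leq1 .
\end{equation}
The total number of invariant colourings is $q^N$, which proves the first
claim.

Subsets of $V$ are colourings with two colours, and they have $e^S$ types. Take
a type $\mathcal{A}$ consisting of sets $A$ with $|A|=a$ and
$\dev(A)\geq\delta n$. Let $U$ be the union of the parts with
$|A\cap g|>a|g|/n$; it depends only on $\mathcal{A}$. For $A'\in\mathcal{A}$
and $D=\tau(A')$, the event $\sigma(D)\in\mathcal{A}$ implies
\[
|\sigma(D)\cap U|\geq a|U|/n+\delta n .
\]
The mean of the left side is
\[
\langle\mathbf{1}_D,P_{T-L}\mathbf{1}_U\rangle
\leq a|U|/n+e^{-\gamma(T-L)}n\leq a|U|/n+\delta n/2 .
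\]
Apply Lemma \ref{liggett} with $f=e^{u\mathbf{1}_U}$, $u>0$. It bounds the
exponential moments of $|\sigma(D)\cap U|$ by those of a sum of $a$ independent
Bernoulli variables with the same total mean. Hoeffding's bound then gives
\[
\PP(\sigma(D)\in\mathcal{A})\leq e^{-2(\delta n/2)^2/a}\leq e^{-\delta^2n/2}.
\]
Insert this in (\ref{type}) and sum over the types.
\end{proof}

\begin{proof}[Proof of Theorem \ref{PD}]
Fix $\delta\in(0,1)$ and an integer $q\geq\max(2,\theta^2,1/\theta)$. Apply
Lemma \ref{groups} with $\eta=\delta^2/(16q)$ and $K=\max(1,\log q)$. Since
$\g$\relax$\!\!\,$ is at most $2d$, far enough along the sequence we have $n\geq m$,
$T\geq L$ and $e^{-\gamma(T-L)}\leq\delta/2$.

Let $\mathcal{B}$ be the event that $S>\eta n$, or that some $\pi$-invariant
set has $\dev(A)\geq\delta n$. By Lemmas \ref{groups} and \ref{flat},
\[
\PP(\mathcal{B})\leq2e^{\eta n-\delta^2n/2},\qquad
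\EE\,q^N\leq e^{q\eta n}+q^ne^{-Kn}\leq2e^{q\eta n}.
\]
We also have $\EE\,\theta^{2N}\leq\EE\,q^N$ and
$\EE\,\theta^N\geq\EE\,q^{-N}\geq1/\EE\,q^N$. The Cauchy--Schwarz inequality
gives
\begin{equation}\label{bad}
\PP^\theta(\mathcal{B})\leq(\EE\,q^N)^{3/2}\,\PP(\mathcal{B})^{1/2}
\leq4e^{-\delta^2n/8}.
\end{equation}

Choose a part $g_*$ of $\mathcal{P}$ at random, giving $g$ the probability
$|g|/n$. Let $\nu$ be the decreasing sequence of the numbers
$|C\cap g_*|/|g_*|$, where $C$ runs over the cycles of $\pi$. We establish
three properties of $g_*$ and $\nu$.

First, $\nu$ is close to $\lambda$. Given $\pi$ and $\mathcal{P}$, let $A$ be a
random union of cycles, each cycle being included independently with
probability $1/2$. Outside $\mathcal{B}$,
\begin{align*}
\frac14\sum_g\frac{|g|}{n}\sum_C\Big(\frac{|C\cap g|}{|g|}-\frac{|C|}{n}\Big)^2
&=\EE_A\sum_g\frac{|g|}{n}\Big(\frac{|A\cap g|}{|g|}-\frac{|A|}{n}\Big)^2\\
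&\leq\frac2n\,\EE_A\,\dev(A)\leq2\delta .
\end{align*}
Arranging two sequences in decreasing order does not increase their $\ell^2$
distance. Therefore
\begin{equation}\label{close}
\EE^\theta\|\lambda-\nu\|_2^2\leq8\delta+2\PP^\theta(\mathcal{B}).
\end{equation}

Second, $g_*$ is large. Outside $\mathcal{B}$ there are at most $\eta n/\log2$
parts, so
\begin{equation}\label{large}
\PP^\theta(|g_*|\leq1/\delta)\leq\frac{\eta}{\delta\log2}
+\PP^\theta(\mathcal{B})\leq\delta+\PP^\theta(\mathcal{B}).
\end{equation}

Third, the law of $\nu$ is explicit. Condition on $\mathcal{P}$, $g_*$,
$\sigma$, $\tau$ and all $\rho_g$ with $g\neq g_*$. Then $\pi=\pi'\rho_{g_*}$
with $\pi'$ fixed. By Lemma \ref{return}, $N$ differs by a constant from the
number of cycles of $\varphi\rho_{g_*}$. Under $\PP^\theta$ the permutation
$\varphi\rho_{g_*}$ thus has the Ewens law on $|g_*|$ points, and $\nu$ is the
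sequence of its normalized cycle lengths.

Let $F$ be a $1$-Lipschitz function on $\ell^2$ with $|F|\leq1$. Denote its
means under the normalized Ewens cycle lengths on $s$ points and under
$\mathrm{PD}(\theta)$ by $F_s$ and $F_\infty$. By (\ref{bad}), (\ref{close})
and (\ref{large}),
\[
\limsup\big|\EE^\theta F(\lambda)-F_\infty\big|
\leq\sqrt{8\delta}+2\delta+\sup_{s>1/\delta}|F_s-F_\infty| .
\]
The right side tends to zero with $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{expander}]
Choose $i$ and $\alpha>0$ so that the open set
\[
\{\lambda:\ \lambda_1+\dots+\lambda_i>1-\epsilon,\ \lambda_i>\alpha\}
\]
has $\mathrm{PD}(\theta)$-probability greater than $1-\epsilon$. If no $T_0$
and $n_0$ worked with this $\alpha$, there would be a sequence of
counterexamples with $n\to\infty$ and $\gamma T\geq\gamma_0T\to\infty$. This
contradicts Theorem \ref{PD}.
\end{proof}

\begin{thebibliography}{GUW}

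\bibitem[AK]{AK} Alon, G.; Kozma, G. Comparing with octopi. Ann. Inst. Henri
Poincar\'e Probab. Stat. 56 (2020), 2672--2685.

\bibitem[A]{A} Angel, O. Random infinite permutations and the cyclic time
random walk. Discrete Math. Theor. Comput. Sci. Proc. AC (2003), 9--16.

\bibitem[ABT]{ABT} Arratia, R.; Barbour, A. D.; Tavar\'e, S. Logarithmic
Combinatorial Structures: a Probabilistic Approach. European Mathematical
Society, Z\"urich, 2003.

\bibitem[ES]{ES} Elboim, D.; Sly, A. Infinite cycles in the interchange process
in five dimensions. arXiv:2211.17023.

\bibitem[GRS]{GRS} Gandolfo, D.; Ruiz, J.; Shlosman, S. A manifold of pure
Gibbs states of the Ising model on a Cayley tree. J. Stat. Phys. 148 (2012),
999--1005; arXiv:1207.0983.

\bibitem[GUW]{GUW} Goldschmidt, C.; Ueltschi, D.; Windridge, P. Quantum
Heisenberg models and their probabilistic representations. Contemp. Math. 552
(2011), 177--224.

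\bibitem[H]{H} Hammond, A. Infinite cycles in the random stirring model on
trees. Bull. Inst. Math. Acad. Sin. (N.S.) 8 (2013), 85--104.

\bibitem[L]{L} Liggett, T. M. Interacting Particle Systems. Springer, New York,
1985.

\bibitem[LP]{LP} Lyons, R.; Peres, Y. Probability on Trees and Networks.
Cambridge University Press, 2016.

\bibitem[P]{P} Poudevigne, R. Macroscopic cycles for the interchange and
quantum Heisenberg models on random regular graphs. Preprint, 2022.

\bibitem[S]{S} Schramm, O. Compositions of random transpositions. Israel J.
Math. 147 (2005), 221--243.

\bibitem[T]{T} T\'oth, B. Improved lower bound on the thermodynamic pressure of
the spin 1/2 Heisenberg ferromagnet. Lett. Math. Phys. 28 (1993), 75--84.

\end{thebibliography}
\end{document}
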